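\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sdiff}{\operatorname{s}^{\operatorname{diff}}_K}
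\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Differential signature and normal $D$-simple rings]{Differential signature and the singularities of normal $D$-simple rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The differential signature was proposed as a counterpart of the $F$-signature that also makes sense in characteristic zero. We prove that, for a normal singularity in characteristic zero, it is always a rational number, that it is positive exactly when the ring is $D$-simple, and that in this case the singularity is of klt type. In particular, normal $D$-simple rings are Cohen--Macaulay and have rational singularities. No hypothesis is made on the canonical divisor, on a grading, or on the reductions modulo $p$.

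These statements follow from a structure theorem. For a normal $D$-simple ring, the associated graded ring of the differential operators is finitely generated, and its spectrum has symplectic singularities. We also show that Bernstein--Sato polynomials exist over such rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For an $F$-finite reduced local ring $R$ of prime characteristic, the $F$-signature $s(R)$ measures how much of $R^{1/p^e}$ is free. It exists as a limit \cite{Tuc}, and it is positive if and only if $R$ is strongly $F$-regular \cite{AL}. Strong $F$-regularity can in turn be read off from differential operators: an $F$-pure local ring is strongly $F$-regular if and only if it is \emph{$D$-simple}, that is, simple as a module over its ring of differential operators \cite{Smi}. In characteristic zero, the role of strong $F$-regularity is played by the klt condition. A normal affine variety $X$ is \emph{of klt type} if $(X,\Delta)$ is Kawamata log terminal for some effective $\QQ$-divisor $\Delta$.

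Brenner, Jeffries, and N\'u\~nez-Betancourt \cite{BJN} introduced an invariant that is defined in every characteristic. Let $(R,\m)$ be a local $K$-algebra of dimension $d$, and let $D^n_{R|K}$ be the module of differential operators of order at most $n$. The \emph{differential signature} of $R$ is
\[
\sdiff(R)=\limsup_{n\to\infty}\frac{\lambda_R(R/\m^{\langle n\rangle})}{n^d/d!},
\qquad\text{where}\qquad
\m^{\langle n\rangle}=\{f\in R\mid D^{n-1}_{R|K}\,f\subseteq\m\}.
\]
They proved the following for normal singularities in characteristic zero.
\begin{itemize}
\item[(a)] If $\sdiff(R)>0$, then $R$ is $D$-simple \cite[Theorem 4.26]{BJN}.
\item[(b)] If $\sdiff(R)>0$, then $R$ is log terminal, provided that $R$ has dense $F$-pure type and a finitely generated anticanonical cover \cite[Theorem 5.27]{BJN}, or that $R$ is a standard graded Gorenstein isolated singularity \cite[Corollary 4.49]{BJN}.
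\item[(c)] The signature is a limit and is rational, provided that $\gr D_{R|K}$ is finitely generated \cite[Theorem 9.8]{BJN}.
\end{itemize}
Mallory showed that a klt singularity need not be $D$-simple, and asked whether a $D$-simple log canonical singularity must be klt \cite[Remark 8.5]{Mal}. Recently, Kim proved that a $D$-simple variety is of klt type if it is the geometric generic fiber of a family with a dense set of fibers of klt type \cite{Kim}. As far as we know, it was open whether a normal $D$-simple ring is even Cohen--Macaulay.

We prove the converse of (a), and we remove all of the provisos in (b) and (c).

\begin{theorem}\label{ThmSignature}
Let $R$ be the local ring of a closed point on a normal variety over an algebraically closed field $K$ of characteristic zero.
\begin{itemize}
\item[(i)] $\sdiff(R)$ is a limit and is a rational number.
\item[(ii)] $\sdiff(R)>0$ if and only if $R$ is $D$-simple.
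\item[(iii)] If $\sdiff(R)>0$, then $R$ is of klt type.
\end{itemize}
\end{theorem}

The source of these statements is the geometry of the cotangent bundle. Let $X=\Spec R$ be a normal affine variety with smooth locus $U$, and set
\[
B=H^0(T^*U,\cO_{T^*U})=\bigoplus_{j\ge0}H^0(U,\Sym^jT_U).
\]
Taking symbols embeds $\gr D_{R|K}$ in $B$. In general these rings are not Noetherian; the cubic cone is the classical example \cite{BGG}. Fu and Liu ask when $B$ is finitely generated, and they study when $\Spec B$ is a symplectic variety \cite{FL}. Recall that a normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form that extends to a regular form on a resolution \cite{Bea}. Our main result says that a single operator suffices.

\begin{theorem}\label{ThmMain}
Let $R$ be a normal domain of finite type over an algebraically closed field $K$ of characteristic zero. Suppose that $\delta(c)=1$ for some $\delta\in D_{R|K}$ and some $c\in R$ that vanishes on the singular locus. This holds whenever $R$ is $D$-simple. Then:
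\begin{itemize}
\item[(i)] $B$ is finitely generated, and $\Spec B$ has symplectic singularities.
\item[(ii)] $R$ is of klt type. In particular, $R$ is Cohen--Macaulay and has rational singularities.
\item[(iii)] $\gr D_{R|K}=B$. In particular, $D_{R|K}$ is finitely generated and Noetherian.
\item[(iv)] Every nonzero $f\in R$ has a Bernstein--Sato polynomial: there are $0\ne b(s)\in K[s]$ and $\theta(s)\in D_{R|K}[s]$ with $\theta(s)f^{s+1}=b(s)f^s$.
\end{itemize}
\end{theorem}

The main difficulty is that there is initially no Noetherian ring on which to do birational geometry: neither $B$ nor the anticanonical cover is known to be finitely generated. We work instead with valuations on $T^*U$. For each valuation we compare its log discrepancy with the order of the pole of the Poisson bracket, and we do so in two steps.

In Section~\ref{SecCharP}, we show that the operator $\delta$ forces the bracket to have poles over the singular locus. The principal symbol of $\delta$ is not enough for this, because the equation $\delta(c)=1$ may be due to terms of lower order. We reduce modulo $p$ and take the norm of $\delta$ to the center. The result is a function on $T^*U$ that records all of the terms of $\delta$.

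In Section~\ref{SecFG}, we show that poles of the bracket improve the integrability of the Liouville measure by a definite amount. The tool is the Bochner formula for K\"ahler metrics on Fujita approximations. After finitely many improvements all of the relevant log discrepancies are positive, and finite generation follows from \cite{BCHM}. Sections~\ref{SecLift} and~\ref{SecBS} contain the consequences for operators and for the signature.

Several techniques are borrowed. The Frobenius argument in Section~\ref{SecCharP} is that of Musta\c{t}\u{a} \cite{Mus}. The regularized Bochner formula follows Guenancia \cite{Gue}, and the use of an auxiliary Monge--Amp\`ere equation as a barrier follows Guo, Phong, Song, and Sturm \cite{GPSS}. Lemma~\ref{LemFujita} is an estimate of the kind conjectured by Li and proved by Trusiani \cite{Tru}; we give a direct proof of the case that we need. Section~\ref{SecLift} rests on the quantizations of Bezrukavnikov--Kaledin and Losev \cite{BK,Los}.

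\section{Symbols and valuations}\label{SecSetup}

Theorem~\ref{ThmMain} is classical when $R$ is regular. Its hypothesis involves finitely many data, and its conclusions are unaffected by extensions of algebraically closed fields. We therefore assume that $R$ is not regular and that $K=\CC$. Since $R$ is normal, $D^j_{R|\CC}$ is the module of operators of order at most $j$ on $U$.

\subsection{A compactification of the cotangent bundle}

\begin{setup}\label{Setup}
Let $R$, $c$, and $\delta$ be as in Theorem~\ref{ThmMain}, and set $d=\dim R$ and $n=2d$. Write $X=\overline X\setminus H$, where $\overline X$ is normal and projective and $H$ is an effective ample Cartier divisor. Let $\mathcal I$ be the ideal sheaf of the singular locus of $\overline X$. Let $Z\to\overline X$ be a resolution, obtained by blowing up centers over that locus, with $\mathcal I\cO_Z=\cO_Z(-G)$. Let $Y\to Z$ be the $\PP^d$-bundle that compactifies $T^*Z$, and let $Y_\infty=Y\setminus T^*Z$.
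\end{setup}

We use the same letter for a Cartier divisor and its pullbacks, and we view sections of divisors as rational functions. Let $\omega$ be the symplectic form on $T^*Z$, let $\Omega=\omega^d$, and let $\pi$ be the Poisson bivector. In local coordinates $\pi=\sum\partial_{\xi_i}\wedge\partial_{x_i}$. Hence $\pi$ is regular on $Y$, and $\dv\Omega=-(d+1)Y_\infty$.

\begin{lemma}\label{LemLambda}
There are positive integers $a,b$ such that $\Lambda=Y_\infty+aH+bG$ has the following properties.
\begin{itemize}
\item[(i)] $\Lambda=A+G'$, where $A$ is very ample and $G'\ge0$ is supported on $G$.
\item[(ii)] $H^0(Y\setminus G,k\Lambda)=H^0(Y,k\Lambda)$ for all $k\geq 0$.
\item[(iii)] $\cO(aH)$ and $\mathcal I(aH)$ are globally generated, and $c\in\fa:=H^0(\overline X,\mathcal I(aH))$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $b$ so that $\cO_Z(-bG)$ kills the cokernel of $\Omega^1_{\overline X}\otimes\cO_Z\to\Omega^1_Z$. An element of $H^0(Y\setminus G,k\Lambda)$ is a sum of sections $\sigma_j$ of $\Sym^jT(kaH)$ on the smooth locus of $\overline X$, with $j\le k$. By normality, $\sigma_j$ extends to a map $\Sym^j\Omega^1_{\overline X}\to\cO(kaH)$. So its poles on $Z$ are bounded by $jbG$, which proves (ii).

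Choose $G_1\geq 0$ supported on $G$ with $-G_1$ ample over $\overline X$. For $j\gg0$ and then $a\gg0$, the divisor $A=Y_\infty+aH-jG_1$ is very ample and (iii) holds.
\end{proof}

We have $T^*U=Y\setminus\Lambda$. The spaces $F_k=H^0(Y,k\Lambda)$ are finite-dimensional graded subspaces of $B$. They contain $1$, and $F_1$ embeds $T^*U$ in an affine space.

\subsection{Valuations}

By a \emph{divisorial valuation} we mean $w=\ord_E$, where $E$ is a prime divisor on a smooth projective birational model of $Y$. If $F$ is a finite-dimensional space of functions, then $w(F)$ denotes the minimum of $w$ on $F$. If $\Delta$ is a Cartier divisor, then $w(\Delta)$ is the value of a local equation at the center of $w$.

\begin{definition}
For a divisorial valuation $w=\ord_E$ and $m\geq 1$, set
\[
\ld(w)=1+\ord_E\Omega,\qquad \rho_m(w)=-\frac{w(F_m)}m,\qquad
\kappa(w)=\sup_{f,g\in\CC(Y)^\times}\bigl(w(fg)-w(\{f,g\})\bigr).
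\]
We write $\kappa^+=\max(\kappa,0)$, and we define $\rho_m$ in the same way for any valuation.
\end{definition}

Thus $\ld$ is the log discrepancy of the Liouville form, and $\kappa$ is the order of the pole of $\pi$ in a logarithmic frame. We have $F_1^m\subseteq F_m$, and $F_1$ contains the base point free systems $H^0(A)$ and $H^0(aH)$. Also, $w(\fa)=w(G)-aw(H)$. It follows that
\begin{equation}\label{EqBasic}
0\le\rho_m(w)\le w(\Lambda),\quad
\rho_m(w)\ge w(Y_\infty)-w(G'),\quad
w(G)\le w(\fa)+\rho_m(w).
\end{equation}

We normalize $dd^c$ so that $dd^c\log|f|^2=[\dv f]$. Fix a smooth metric on $\cO(\Lambda)$, and define $\Phi_0$ on $T^*U$ by $|1|^2=e^{-\Phi_0}$. Let $\cP$ be the set of plurisubharmonic functions $\Psi$ on $T^*U$ with $\sup(\Psi-\Phi_0)=0$. These are the normalized semipositive singular metrics on $\cO(\Lambda)$. For $m\ge1$, set $\Phi_m=\frac1m\log\sum|f_i|^2$, where the $f_i$ form a basis of $F_m$. Let $|s_G|\le 1$ be the norm of the canonical section of $\cO(G)$ in a smooth metric.

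We use the following form of the Ohsawa--Takegoshi theorem; see \cite[Chapters 12 and 13]{Dem}. Fix a smooth positive metric on $A$ and an integer $k_0\gg0$. For every line bundle $M$ with a semipositive singular metric, and every point at which the weight of the metric is finite, there is a section of $M+k_0A$ that has norm one at the point and $L^2$-norm bounded by a uniform constant. We enlarge $k_0$ so that $k_0A-K_Y-(n+1)A$ is globally generated, and we fix $C_1$ with $k_0G'\le C_1G$.

\begin{lemma}\label{LemUniform}
For each $m\ge k_0$ there is a constant $C$ such that
\[
\Psi\le\Phi_m-\frac{C_1}m\log|s_G|^2+C\qquad\text{for all }\Psi\in\cP.
\]
Consequently, $\rho_k(w)\le\rho_m(w)+\frac{C_1}mw(G)$ for all $k\geq 1$ and all divisorial $w$.
\end{lemma}

\begin{proof}
Apply the extension theorem to the metric $(m-k_0)\Psi$ at a point $y$. Since $\Psi\le\Phi_0$, the resulting sections lie in a bounded subset of $H^0(m\Lambda-k_0G')\subseteq F_m$. Evaluating at $y$ gives
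\[
(m-k_0)\Psi+k_0\Phi_0+C_1\log|s_G|^2\le m\Phi_m+C.
\]
The first claim follows from $\Psi\le\Phi_0$. For the second, take $\Psi$ to be $\Phi_k$ minus a constant, and compare the growth of the two sides along $w$.
\end{proof}

\section{Poles of the bracket via prime characteristic}\label{SecCharP}

This is the only section in which the operator $\delta$ is used.

We recall the facts that we need from \cite[\S\S1.2--1.3]{BMR}. Let $V$ be a smooth variety over an algebraically closed field $\kk$ of characteristic $p$. Let $\cD_V$ be the sheaf of crystalline differential operators, that is, the enveloping algebra of $T_V$. It is finite over its center, and the center is the image of the embedding
\[
\iota:(\cO_{T^*V})^p\longrightarrow\cD_V,\qquad \iota\Bigl(\sum g_\alpha^p\xi^{p\alpha}\Bigr)=\sum g_\alpha^p\partial^{p\alpha}.
\]
This embedding does not depend on the \'etale coordinates used to write it.

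Let $v$ be a positive multiple of $\ord_E$, where $E$ is a prime divisor on a smooth model of $V$. Choose \'etale coordinates $x_1,\dots,x_d$ at the generic point of $E$, with $E=\{x_1=0\}$. Set $\theta_i=x_i\partial_i$ and $\vartheta_i=x_i\xi_i$. In any characteristic, we define
\[
\nu_v\Bigl(\sum g_\alpha\theta^\alpha\Bigr)=\tilde v\Bigl(\sum g_\alpha\vartheta^\alpha\Bigr)=\min_\alpha v(g_\alpha).
\]
Then $\tilde v$ is a valuation on the function field of $T^*V$. The $\theta_i$ commute with each other and do not decrease $v$. Hence $\nu_v$ defines a filtration on the rational operators whose associated graded ring is a skew polynomial ring over a domain, and so $\nu_v$ is a valuation. Moreover, $v(\delta g)\ge\nu_v(\delta)+v(g)$. In characteristic $p$ we have $\iota(\vartheta_i^p)=\theta_i^p-\theta_i$, so that $\nu_v(\iota f)=\tilde v(f)$.

\begin{lemma}\label{LemNorm}
Let $V$ be as above, and let $0\ne\delta\in H^0(V,\cD_V)$. There are $r\ge1$ and a regular function $f$ on $T^*V$, of degree $r\ord(\delta)$ along the fibers, such that $\tilde v(f)=r\,\nu_v(\delta)$ for every $v$ as above.
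\end{lemma}

\begin{proof}
Let $Q$ be the division ring of fractions of $\cD_V$. Let $r$ be the degree of the minimal polynomial of $\delta$ over the center of $Q$, and let $z$ be its constant term. The center of $\cD_V$ is normal and $\delta$ is integral over it. Thus $z=\iota(f)$ with $f$ regular on $T^*V$.

By Wedderburn's factorization theorem \cite[(16.9)]{Lam}, $\pm z$ is a product of $r$ conjugates of $\delta$. Therefore $\nu(z)=r\nu(\delta)$ for every real valuation $\nu$ of $Q$. We apply this to each $\nu_v$ and to the negative of the order.
\end{proof}

\begin{proposition}\label{PropPoles}
In Setup~\ref{Setup}, there is $0<\eta\le1$ such that, for all $m\ge2k_0$ and all divisorial valuations $w$,
\[
\kappa^+(w)+\rho_m(w)\ \ge\ \eta\,w(\fa)-\frac{C_1}m\,w(G).
\]
\end{proposition}

\begin{proof}
Let $v_1,\dots,v_t$ be the orders of vanishing along the components of $H$. Fix an integer $\ell\ge1$ with $\ell\ge\ord\delta$ and $\ell\ge-\nu_{v_i}(\delta)$ for all $i$. We show that $\eta=1/(2\ell)$ works.

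We may assume that $w(\fa)>0$. Then the restriction $v$ of $w$ to $\CC(X)$ is nontrivial, so it is a positive multiple of a divisorial valuation. Since $\delta(c)=1$,
\begin{equation}\label{EqDelta}
\nu_v(\delta)\le-v(c)\le-w(\fa).
\end{equation}

We first compare $w$ with $\tilde v$. Up to sign, $\partial/\partial\vartheta_i=x_i^{-1}\{x_i,-\}$, so this derivation decreases $w$ by at most $\kappa(w)$. A homogeneous element of $F_m$ has degree at most $m$, and its coefficients are constant multiples of its derivatives of that order. Hence
\begin{equation}\label{EqGauss}
\rho_m(\tilde v)\le\rho_m(w)+\kappa^+(w).
\end{equation}

We now bound $\rho_m(\tilde v)$ from below. Spread out over a finitely generated $\ZZ$-algebra the following data: Setup~\ref{Setup}, the divisors and coordinates that define $v$ and the $v_i$, and a basis of $F_m$. Pass to a general geometric fiber of characteristic $p$, and keep the same notation. The generality ensures that
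\begin{itemize}
\item $\overline X$ is normal, and Lemma~\ref{LemLambda} and the global generation of $k_0A-K_Y-(n+1)A$ persist;
\item the chosen basis reduces to a basis of $F_m$, and $\delta$ reduces to a section of $\cD_U$;
\item the numbers $\tilde v(F_m)$, $v(G)$, $\nu_v(\delta)$, and $\nu_{v_i}(\delta)$ do not change.
\end{itemize}

Take $r$ and $f$ from Lemma~\ref{LemNorm}, applied to $U$. The poles of $f$ along $Y_\infty$ and along the components of $H$ have order at most $r\ell$. By Lemma~\ref{LemLambda}(ii), $f\in H^0(Y,r\ell\Lambda)$.

Let $M=(m-k_0)\Lambda$, $q=p^e$, and $j=\lfloor q(m-k_0)/(r\ell)\rfloor$. Then $f^j$ is a section of $qM$. It defines a map $\cO_Y\to\cO(M)\otimes F^e_*\cO_Y$, and hence a map
\[
(F^e_*\cO_Y)^\vee\longrightarrow\cO(M),
\]
whose image we write as $\mathfrak c\,\cO(M)$. Locally, the section $f^j$ lies in $\mathfrak c^{[q]}\cO(qM)$. Thus
\[
q\,\tilde v(\mathfrak c)\le j\,\tilde v(f)+q\,\tilde v(M).
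\]
By duality,
\[
(F^e_*\cO_Y)^\vee\otimes\cO(K_Y+(n+1)A)=F^e_*\cO(K_Y+q(n+1)A).
\]
For $q\gg0$, Serre vanishing shows that this sheaf is $0$-regular with respect to $A$, so it is globally generated. Therefore $\mathfrak c\,\cO(M+k_0A)$ is globally generated. We obtain $g\in H^0(M+k_0A)\subseteq F_m$ with
\[
\tilde v(g)\le\frac jq\,\tilde v(f)-k_0\tilde v(A)\le\frac{jr}q\,\nu_v(\delta)+C_1v(G).
\]
Letting $q\to\infty$ and using \eqref{EqDelta}, we find that
\[
\rho_m(\tilde v)\ge\frac{m-k_0}{m\ell}\,w(\fa)-\frac{C_1}m\,w(G).
\]
This is an inequality between numbers from characteristic zero. Together with \eqref{EqGauss}, it proves the claim.
\end{proof}

\section{Finite generation of symbols}\label{SecFG}

\begin{definition}
Fix $m\ge k_0$. A pair of real numbers $(\gamma,N)$ is \emph{$m$-admissible} if $\gamma\ge0$, $N\ge\gamma+d+1$, and
\[
\alpha(w):=\ld(w)+\gamma\,w(\fa)+N\rho_m(w)>0
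\]
for every divisorial valuation $w$.
\end{definition}

Our goal is to find an admissible pair with $\gamma=0$. The following estimate allows us to decrease $\gamma$.

\begin{proposition}\label{PropBochner}
If $(\gamma,N)$ is $m$-admissible, then for every divisorial valuation $w$,
\[
2\alpha(w)\ \ge\ \kappa(w)-\frac{C_1N}m\,w(G).
\]
\end{proposition}

Until the end of its proof we fix $m$, $\gamma$, and $N$. The letter $C$ denotes constants that do not depend on the parameters $k$ and $\epsilon$ introduced below.

\subsection{Fujita approximations}

Let $k\ge k_0$ run through the factorials. Choose a smooth model $Y_k\to Y$, obtained by blowing up centers over $G$, on which $G$ has simple normal crossing support and the base ideals of $|k\Lambda|$ and $|m\Lambda|$ are invertible. Write $\Lambda=M_k+\Gamma_k$, where $k\Gamma_k$ is the fixed part of $|k\Lambda|$. Then $M_k$ is nef and $0\le\Gamma_k\le G'$. Let $P_k$ be the divisor of poles of $\pi$ on $Y_k$.

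\begin{lemma}\label{LemFujita}
As $k\to\infty$, we have $M_k^n\to\vol(\Lambda)>0$, $G\cdot M_k^{n-1}\to0$, and $P_k\cdot M_k^{n-1}\to0$.
\end{lemma}

\begin{proof}
The first limit is \cite[Theorem 11.4.11]{Laz}. The orthogonality estimate \cite[Theorem 4.1]{BDPP}, applied to $\Lambda+G=M_k+(\Gamma_k+G)$, reads
\[
\bigl((\Gamma_k+G)\cdot M_k^{n-1}\bigr)^2\le C\bigl(\vol(\Lambda+G)-M_k^n\bigr).
\]
Since $\vol(\Lambda+G)=\vol(\Lambda)$ by Lemma~\ref{LemLambda}(ii), the second limit follows.

For the third, let $E$ be a component of $P_k$ with $E\cdot M_k^{n-1}>0$, and let $w=\ord_E$. Since $\pi$ is regular on $Y$, the center $y\in Y$ of $w$ lies in $G$. It suffices to show that the pole of $\pi$ along $E$ has order at most $Cw(G)$.

Choose $f_*\in H^0(A)$ such that $A_*=A+\dv f_*$ avoids $y$. Fix $j$, independently of $k$, such that $T_Y(jA)$ is globally generated. The rational vector fields $\zeta$ with poles bounded by $jA_*$ then generate $T_Y$ at $y$. Set $k'=k+j+1$ and $\sigma_k=w(\Lambda)-\rho_k(w)\geq 0$.

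Let $f\in F_k$ have the minimal value of $w$, and set $u=f/f_*^k$. Then $w(u)=k\sigma_k-kw(G')$. The poles of $\zeta u$ are bounded by $k'(A_*+G')$, so $f_*^{k'}\zeta u\in F_{k'}$. By Lemma~\ref{LemUniform},
\[
w(\zeta u)\ge k'\sigma_{k'}-k'w(G')\ge k\sigma_k-C_1w(G)-k'w(G').
\]
Hence $w(\zeta u/u)\ge-Cw(G)$. The same bound holds for a local equation $t$ of $G$ at $y$ in place of $u$.

Because $E\cdot M_k^{n-1}>0$, there are functions $u_0,\dots,u_{n-1}$ as above whose ratios $u_i/u_0$ restrict to a transcendence basis of $\CC(E)$. The forms $d\log(u_i/u_0)$ and $d\log t$ are a basis of $\Omega^1_{Y_k}(\log E)$ at the generic point of $E$. We have shown that their coefficients in a frame of $\Omega^1_Y$ have value at least $-Cw(G)$. Since $\pi$ is regular on $Y$, it takes any two of them to a function of value at least $-2Cw(G)$.
\end{proof}

Choose an effective exceptional $\QQ$-divisor $E'$ on $Y_k$ with $A-E'$ ample. For small $t>0$, the divisor $\beta_k=(1-t)M_k+t(A-E')$ is ample. Taking $t$ small enough in terms of $k$, we arrange that
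\begin{equation}\label{EqBeta}
\Lambda=\beta_k+\Gamma'_k,\quad 0\le\Gamma_k'\le CG,\quad \beta_k^n\to\vol(\Lambda),\quad (G+P_k)\cdot\beta_k^{n-1}\to0.
\end{equation}
A K\"ahler form $\chi$ in the class $\beta_k$ has a unique potential $\Psi_\chi\in\cP$. As currents on $Y_k$,
\begin{equation}\label{EqCurrents}
dd^c\Psi_\chi=\chi+[\Gamma'_k]-[\Lambda],\qquad dd^c\Phi_m=\theta+[\Gamma_m]-[\Lambda].
\end{equation}
Here $\theta\ge0$ is a smooth form, and $m\Gamma_m$ is the fixed part of $|m\Lambda|$.

\subsection{A uniform estimate}

Let $c_1,\dots,c_r$ be a basis of $\fa$. On $T^*U$ we consider the measure
\[
\mu=\Bigl(\sum|c_i|^2\Bigr)^{\gamma}e^{-N\Phi_m}\,|\Omega|^2.
\]
Since $\log\sum|c_i|^2$ is plurisubharmonic and $\gamma\ge0$, the Ricci form of $\mu$ is at most $N\theta$ on $T^*U$.

On $Y_k$ we can write $\mu=\prod|s_i|^{2e_i}\,dV$. Here $dV$ is a smooth volume form, $s_i$ is the canonical section of a component $E_i$ of $\Lambda$, and $e_i=\alpha(\ord_{E_i})-1>-1$. Away from $G$, the divisor $\sum e_iE_i$ equals $(N-d-1)Y_\infty+(N-\gamma)aH$, which is effective. So the poles of $\mu$ lie on the normal crossing divisor $G$, and $\mu$ has $L^q$ density for some $q>1$. As $\epsilon\to0$, the smooth volume forms
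\[
\mu_\epsilon=\prod(|s_i|^2+\epsilon)^{e_i}\,dV
\]
converge to $\mu$ in $L^q(Y_k)$.

Normalized quasi-plurisubharmonic functions on a compact manifold are bounded in $L^{q'}$ for every finite $q'$. Working on one fixed model and using H\"older's inequality, we get
\begin{equation}\label{EqMoment}
\int(\Phi_0-\Psi)^{n+1}\,d\mu\le C\qquad\text{for all }\Psi\in\cP.
\end{equation}

We use Ko{\l}odziej's estimate in the form given by Guedj and Lu \cite[Theorem A]{GL}. Let $\chi_*$ be a K\"ahler form on a compact $n$-fold, and let $\tau$ be a probability measure with $\int(-\psi)^{n+1}d\tau\le C_0$ for all $\chi_*$-plurisubharmonic $\psi$ with $\sup\psi=0$. If $\varphi$ is bounded and $\chi_*$-plurisubharmonic, and $(\chi_*+dd^c\varphi)^n$ is proportional to $\tau$, then the oscillation of $\varphi$ is bounded in terms of $n$ and $C_0$ alone.

\begin{lemma}\label{LemOsc}
There are K\"ahler forms $\chi_*\in\beta_k$ with the following property. Fix $C_0>0$, and let $\epsilon$ be small in terms of $k$. If $\chi_*+dd^c\varphi$ is a K\"ahler form with $(\chi_*+dd^c\varphi)^n\le C_0\mu_\epsilon$, then the oscillation of $\varphi$ is bounded independently of $k$ and $\epsilon$.
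\end{lemma}

\begin{proof}
Fix a K\"ahler form $\chi_0\in\beta_k$. The function $g=\Phi_0-\Psi_{\chi_0}$ is continuous from $Y_k$ to $[0,\infty]$. Let $\varphi^*$ be the largest $\chi_0$-plurisubharmonic function below $g$; it is bounded. It is a decreasing limit of smooth strictly $\chi_0$-plurisubharmonic functions; see \cite[Chapter 8]{GZ}. By compactness, one of these, say $\varphi_*$, satisfies $\varphi^*\le\varphi_*\le g+1$. Set $\chi_*=\chi_0+dd^c\varphi_*$.

Let $\psi$ be $\chi_*$-plurisubharmonic with $\sup\psi=0$, and put $t=\sup(\varphi_*+\psi-g)$. Then $\varphi_*+\psi-t\le\varphi^*\le\varphi_*$, so $t\ge0$. The function $\Psi=\Psi_{\chi_0}+\varphi_*+\psi-t$ lies in $\cP$, and
\[
-\psi\le1+\Phi_0-\Psi.
\]
By \eqref{EqMoment}, $\int(-\psi)^{n+1}d\mu\le C$. For fixed $k$ and small $\epsilon$, the same holds for $\mu_\epsilon$ with $C+1$ in place of $C$, because $\mu_\epsilon\to\mu$ in $L^q$. The volumes $\beta_k^n$ are bounded away from zero, so the estimate of Guedj and Lu applies.
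\end{proof}

\subsection{The Bochner inequality}

\begin{proof}[Proof of Proposition~\ref{PropBochner}]
By Yau's theorem \cite{Yau}, there is a K\"ahler form $\chi\in\beta_k$ with $\chi^n=\lambda\mu_\epsilon$. For $k$ large and $\epsilon$ small, the constant $\lambda$ is close to $\vol(\Lambda)/\mu(Y)$. Let $\Delta=\operatorname{tr}_\chi dd^c$.

\smallskip
\noindent\emph{Step 1: the Ricci curvature.}
Let $\Theta_i$ be the curvature of the metric on $\cO(E_i)$, and set $\lambda_i=\epsilon/(|s_i|^2+\epsilon)$. A direct computation gives
\[
dd^c\log(|s_i|^2+\epsilon)=\tau_i-\Theta_i+\lambda_i\Theta_i,
\qquad
\tau_i=\frac{\sqrt{-1}}{2\pi}\,\frac{\epsilon\,Ds_i\wedge\overline{Ds_i}}{(|s_i|^2+\epsilon)^2}\ge0.
\]
The bound on the Ricci form of $\mu$ says that $\Ric(dV)+\sum e_i\Theta_i\le N\theta$. Therefore
\[
\Ric\chi\le N\theta+\Xi,\qquad\text{where}\quad \Xi=\sum_{e_i<0}|e_i|\,\tau_i+C_k\sum_i\lambda_i\,\chi_*\ge0
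\]
and $C_k$ does not depend on $\epsilon$.

By Lemma~\ref{LemOsc} and the Chern--Levine--Nirenberg inequality, $\int|\log|s_i||\,\chi_*\wedge\chi^{n-1}$ stays bounded as $\epsilon\to0$. Hence $\int\lambda_i\,\chi_*\wedge\chi^{n-1}\to0$, and $\int\tau_i\wedge\chi^{n-1}\to E_i\cdot\beta_k^{n-1}$. Since $\sum_{e_i<0}|e_i|E_i\le G$, we obtain
\[
\limsup_{\epsilon\to0}\int\Xi\wedge\chi^{n-1}\le G\cdot\beta_k^{n-1}.
\]
From now on we choose $\epsilon=\epsilon(k)$ so small that Lemma~\ref{LemOsc} applies, $\int\Xi\wedge\chi^{n-1}\to0$, and $\mu_\epsilon\to\mu$ in total variation as $k\to\infty$.

\smallskip
\noindent\emph{Step 2: a differential inequality.}
The mean curvature of $\bigwedge^2T_{Y_k}$ has eigenvalues $r_i+r_j$ with $i<j$, where the $r_i$ are the eigenvalues of $\Ric\chi$. These sums are at most $\operatorname{tr}_\chi(N\theta+\Xi)$, because $N\theta+\Xi\ge0$. The Bochner formula for the meromorphic section $\pi$ gives
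\[
dd^c\log|\pi|^2_\chi\wedge\chi^{n-1}\ge-(N\theta+\Xi+[P_k])\wedge\chi^{n-1}
\]
in the sense of distributions. Consider
\[
h=\log|\pi|_\chi^2+N(\Phi_m-\Psi_\chi).
\]
By \eqref{EqCurrents}, the terms involving $\theta$ cancel, and
\begin{equation}\label{EqLaplace}
(\Delta h)\,\chi^n\ge-nN\chi^n-\nu_k,\qquad \nu_k=n\,(\Xi+[P_k]+N[\Gamma'_k])\wedge\chi^{n-1}.
\end{equation}
The positive measure $\nu_k$ has total mass tending to zero, by \eqref{EqBeta} and Step 1.

\smallskip
\noindent\emph{Step 3: $h$ is bounded above off a set of small measure.}
Let $\chi_A$ be a fixed K\"ahler form on $Y$ in the class of $A$. On a compact set $Q\subset T^*U$,
\[
h\le C_Q+2\log\operatorname{tr}_{\chi_A}\chi+N(\Phi_0-\Psi_\chi).
\]
We have $\int\chi\wedge\chi_A^{n-1}\le\Lambda\cdot A^{n-1}$. With \eqref{EqMoment}, this shows that $\int_Q\max(h,0)\,d\mu$ is bounded independently of $k$. Take $Q$ to carry nearly all of the mass of $\mu$. By Chebyshev's inequality, there is a constant $C_2$ such that the closed set $S=\{h\ge C_2\}\cup\Lambda$ satisfies
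\[
\int_S\chi^n\le\tfrac12(N+2)^{-n}\beta_k^n\qquad\text{for }k\gg0.
\]
Thus there is a smooth function $0<\phi\le(N+2)^n$ that equals $(N+2)^n$ on $S$ and satisfies $\int\phi\,\chi^n=\beta_k^n$. Use Yau's theorem to solve
\[
(\chi+dd^cu)^n=\phi\,\chi^n,\qquad \sup u=0.
\]
Lemma~\ref{LemOsc}, applied to both metrics, gives $u\ge-C$. The inequality of arithmetic and geometric means gives $\Delta u\ge n(N+1)$ on $S$.

Set $h'=h+u-C_2$. Let $\varsigma:\mathbb R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For any smooth function $g$ we have $\int\varsigma(g)\,\Delta g\,\chi^n\le0$. We apply this to $g=e^{t\Delta}h'$, use \eqref{EqLaplace}, and let $t\to0$. The heat flow preserves positivity and total mass, so
\[
\int\varsigma(h')\,(\Delta u-nN)\,\chi^n\le\nu_k(Y_k).
\]
The function $\varsigma(h')$ vanishes off $S$, and $\Delta u-nN\geq n$ on $S$. Hence the measure of $\Sigma_k=\{h'\ge1\}$ tends to zero. Off $\Sigma_k$ we have $h\le C$. By Lemma~\ref{LemUniform},
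\begin{equation}\label{EqPi}
|\pi|_\chi\le C\,|s_G|^{-C_1N/m}\qquad\text{on }T^*U\setminus\Sigma_k.
\end{equation}

\smallskip
\noindent\emph{Step 4: integrability.}
Fix $f,g\in\CC(Y)$ with $\{f,g\}\ne0$, and fix $t>0$. Put $\varrho_f=|f|^t/(1+|f|^{2t})$. The form
\[
\varrho_f^2\,\sqrt{-1}\,d\log f\wedge\overline{d\log f}
\]
is the pullback by $f$ of a finite measure on $\PP^1$. So it is an average of level sets of $f$. These have bounded degree with respect to $\beta_k$, because $\beta_k\le\Lambda$. It follows that $\int\varrho_f^2\,|d\log f|^2_\chi\,\chi^n\le C$, and likewise for $g$.

We have $|\{f,g\}/fg|\le C\,|\pi|_\chi|d\log f|_\chi|d\log g|_\chi$. By \eqref{EqPi} and the Cauchy--Schwarz inequality, the function
\[
J=\varrho_f\,\varrho_g\,\Bigl|\frac{\{f,g\}}{fg}\Bigr|\,|s_G|^{C_1N/m}
\]
satisfies $\int_{T^*U\setminus\Sigma_k}J\,d\mu_\epsilon\le C$. The function $J$ does not depend on $k$, and it is continuous on a dense Zariski open set. Restricting to compact subsets of that set and letting $k\to\infty$, we conclude that $\int J\,d\mu<\infty$.

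Let $w=\ord_E$, and let $z$ be a local equation of $E$ at a general point. There $\mu$ is comparable to $|z|^{2\alpha(w)-2}$ times Lebesgue measure. The integrability of $J$ forces
\[
2\alpha(w)+t\,(|w(f)|+|w(g)|)+w(\{f,g\})-w(fg)+\frac{C_1N}m\,w(G)>0.
\]
We let $t\to0$ and take the supremum over $f$ and $g$.
\end{proof}

\subsection{Symplectic singularities}

\begin{proposition}\label{PropKlt}
There is an integer $m$ such that $\ld(w)\ge1$ for every divisorial valuation $w$ that is nonnegative on $F_m$.
\end{proposition}

\begin{proof}
Since $Y$ is smooth, $\ld(w)>-(d+1)w(Y_\infty)$. Set $\gamma_0=(d+1)C_1$ and $N_0=\gamma_0+d+1$. By \eqref{EqBasic}, the pair $(\gamma_0,N_0)$ is $m$-admissible for every $m\ge k_0$. Let $I=\lceil8\gamma_0/\eta\rceil$, and choose $m\ge2k_0$ with $C_1(N_0+I+1)/m\le\eta/2$.

Suppose that $(\gamma,N)$ is $m$-admissible and $N\le N_0+I$. Since $\alpha>0$, Proposition~\ref{PropBochner} also holds with $\kappa^+$ in place of $\kappa$. Combining it with Proposition~\ref{PropPoles} and \eqref{EqBasic}, we get
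\[
2\alpha(w)\ge\eta\,w(\fa)-\rho_m(w)-\frac\eta2\,w(G)\ge\frac\eta2\,w(\fa)-2\rho_m(w).
\]
Let $t=\min(\gamma,\eta/8)$. Whatever the sign of $w(\fa)$, it follows that
\[
\alpha(w)-t\,w(\fa)+\rho_m(w)\ge\tfrac12\alpha(w)>0.
\]
Thus $(\gamma-t,N+1)$ is $m$-admissible. After $I$ steps, $(0,N_0+I)$ is $m$-admissible. If $w\ge0$ on $F_m$, then $\rho_m(w)=0$, and so the integer $\ld(w)$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}, parts (i) and (ii)]
Take $m$ from Proposition~\ref{PropKlt}, and let $B'\subseteq B$ be the subalgebra generated by $F_m$. Then $T^*U$ is an open subset of $\Spec B'$. Choose a projective resolution $V\to\Spec B'$ that is an isomorphism over $T^*U$, such that $V\setminus T^*U=\sum E_i$ is a simple normal crossing divisor. With $K_V=\dv\Omega$, the divisor
\[
L=2\Bigl(K_V+\frac12\sum E_i\Bigr)=\sum\bigl(2\ld(\ord_{E_i})-1\bigr)E_i
\]
has a positive coefficient along every $E_i$. Hence $B=\bigcup_jH^0(V,jL)$.

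The pair $(V,\frac12\sum E_i)$ is klt, and $V\to\Spec B'$ is projective and birational. By \cite[Theorem 1.2]{BCHM}, the algebra $\bigoplus_jH^0(V,jL)$ is finitely generated over $B'$. Its homomorphic image $B$ is therefore finitely generated.

The variety $\cX=\Spec B$ is normal and contains $T^*U$ as an open subset. Since $T^*U$ and $\cX$ have the same regular functions, the complement has codimension at least two. So $\omega$ extends to a symplectic form on the smooth locus of $\cX$, and $\Omega$ generates the canonical sheaf. By Proposition~\ref{PropKlt}, $\cX$ has canonical singularities. A variety with canonical singularities, trivial canonical sheaf, and a symplectic form on its smooth locus has symplectic singularities \cite[Theorem 6]{NamA}. This proves (i).

The ring $R=B_0$ is a direct summand of $B$. A direct summand of a ring of klt type is of klt type \cite[Theorem 1.1]{Zhu}. Such rings have rational singularities, which proves (ii).
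\end{proof}

\section{Lifting symbols to operators}\label{SecLift}

The grading of $B$ defines an action of $\CC^\times$ on $\cX$ for which $\omega$ has weight one. Let $\widetilde\cX\to\cX$ be a $\QQ$-factorial terminalization \cite{BCHM}. We may take it to be equivariant, because the minimal model program is equivariant for connected groups. Let $W$ be the smooth locus of $\widetilde\cX$. It is a symplectic variety that contains $T^*U$.

The singular locus of $\widetilde\cX$ has codimension at least four \cite[Corollary 1]{NamB}. Moreover, $\widetilde\cX$ is Cohen--Macaulay and $\cO_{\widetilde\cX}$ has no higher cohomology. Hence
\begin{equation}\label{EqVanishing}
H^0(W,\cO_W)=B,\qquad H^1(W,\cO_W)=H^2(W,\cO_W)=0.
\end{equation}

A \emph{graded quantization} of $W$ is an equivariant sheaf $\cA$ of flat and complete $\CC[[\hbar]]$-algebras, with $\hbar$ of weight one, together with an identification $\cA/\hbar\cA=\cO_W$ under which $\hbar^{-1}[\,,]$ induces the Poisson bracket. By \cite{BK} and \cite[\S\S2.2--2.3]{Los}, the vanishing \eqref{EqVanishing} implies that $W$ has a graded quantization that is \emph{even}. This means that it is isomorphic, as a graded quantization, to its opposite algebra with $\hbar$ replaced by $-\hbar$.

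We also use sheaves of twisted differential operators on $U$ \cite[\S2]{BB}. They are classified by a complex vector space, in which the usual operators correspond to $0$. Conjugation by a line bundle $\mathcal L$ adds $c_1(\mathcal L)$, and passing to the opposite algebra sends a class $t$ to $c_1(K_U)-t$.

\begin{proof}[Proof of Theorem~\ref{ThmMain}(iii)]
Let $\cA$ be a graded quantization of $W$. For an open set $U'\subseteq U$, let $\cT^j(U')$ be the space of sections of $\cA$ of weight $j$ on $T^*U'$. Functions on $T^*U'$ have nonnegative weights. So $\cT^j=0$ for $j<0$, and we have exact sequences
\[
0\longrightarrow\cT^{j-1}\xrightarrow{\ \hbar\ }\cT^j\longrightarrow\Sym^jT_U\longrightarrow0.
\]
Thus $\cT(\cA)=\varinjlim\cT^j$ is a sheaf of twisted differential operators on $U$. By \eqref{EqVanishing}, each element of $B_j$ lifts to a section of $\cA$ of weight $j$ on $W$. It is therefore the symbol of a global section of $\cT^j$. It remains to find $\cA$ such that the class of $\cT(\cA)$ is zero.

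Start with an even $\cA$. Then $\cT(\cA)$ is isomorphic to its opposite, so its class is $\frac12c_1(K_U)$. We remove this class by twisting $\cA$.

We work with $\CC^\times$-stable open sets, and we recall that $W$ is covered by affine ones. Let $\cG_r$ be the sheaf of equivariant $\CC[[\hbar]]$-algebra automorphisms of $\cA$ that are trivial modulo $\hbar^r$. A section of $\cG_r$ has the form $1+\hbar^r\zeta$ modulo $\hbar^{r+1}$, where $\zeta$ is a symplectic vector field. The corresponding closed one-form has weight $1-r$.

For $r\ge2$, contraction with the Euler field shows that this form is $du$ for a unique function $u$ of weight $1-r$. Every such $u$ occurs locally, by exponentiating an inner derivation. So for $r\ge2$, the sheaf $\cG_r/\cG_{r+1}$ is the part of $\cO_W$ of weight $1-r$, and it is central in $\cG_1/\cG_{r+1}$. This has two consequences.
\begin{itemize}
\item[(1)] Every $\cG_1/\cG_2$-torsor on $W$ lifts to a $\cG_1$-torsor, since $H^2(W,\cO_W)=0$.
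\item[(2)] A $\cG_1$-torsor on $T^*U$ is determined by the induced $\cG_1/\cG_2$-torsor, since $H^1(T^*U,\cO)$ has no negative weights.
\end{itemize}

If $g$ is a homogeneous unit with a homogeneous lift $\hat g$ to $\cA$, then $\exp(-\frac12\log\operatorname{Ad}\hat g)$ is a section of $\cG_1$. We call it conjugation by $g^{-1/2}$. Its class in $\cG_1/\cG_2$ depends only on $d\log g$, and does so additively.

Pull back a canonical divisor of $U$ to $T^*U$, and take its closure in $W$. This is an invariant divisor, so it has homogeneous transition functions $g_{ij}$. Conjugation by the $g_{ij}^{-1/2}$ defines a $\cG_1/\cG_2$-torsor on $W$. Lift it by (1), and let $\cA'$ be the corresponding twist of $\cA$. By (2), the restriction of $\cA'$ to $T^*U$ is obtained from that of $\cA$ by conjugating with the $-\frac12$ powers of transition functions of $K_U$. Hence $\cT(\cA')$ has class $\frac12c_1(K_U)-\frac12c_1(K_U)=0$.
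\end{proof}

\section{Bernstein--Sato polynomials and differential signature}\label{SecBS}

\subsection{Bernstein--Sato polynomials}

\begin{lemma}\label{LemClosed}
For every nonzero $f\in R$, there are finitely many $\sigma_j\in B_j$ with $\sum_j\sigma_j(d\log f)=1/f$.
\end{lemma}

\begin{proof}
Let $R'\subseteq R_f$ be the image of $B$ under evaluation at $d\log f$. It is a finitely generated algebra that contains $R$. Suppose that $f$ is not a unit of $R'$. Then there is a divisorial valuation ring $\cO_v\supseteq R'$ of $\CC(X)$ with $v(f)>0$.

Take an equivariant resolution of $\cX$ that is an isomorphism over $T^*U$. The map $\Spec\cO_v\to\cX$ sends the generic point into $T^*U$, so it lifts to the resolution. The tautological one-form of $T^*U$ is the contraction of $\omega$ with the Euler field. It is regular on the resolution by Theorem~\ref{ThmMain}(i). Its pullback to $\Spec\cO_v$ is $d\log f$, which has a pole. This is a contradiction.
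\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}(iv)]
Spread out $R$, $U$, $f$, $\cX$, and the $\sigma_j$ of Lemma~\ref{LemClosed} over a regular finitely generated $\ZZ$-algebra $S\subset\CC$. Let $D_S$ be the ring of $S$-linear crystalline operators on $U_S$. After enlarging $S$, we may assume that $\cX_S$ is flat over $S$ with normal fibers, and that the complement of $T^*U_S$ has codimension at least two in each fiber. By part (iii), we may also assume that a set of generators of $B_S$ lifts to $D_S$. Then $\gr D_S=B_S$, and $D_S\otimes_S\kk$ surjects onto $H^0(U_\kk,\cD_{U_\kk})$ for every geometric point $S\to\kk$.

Let $\mathcal M=R_S[1/f][s]\,f^s$. It is the union of the submodules $M_j=D_S[s]f^{s+j}$ for $j\in\ZZ$. The quotient $M_0/M_1$ is cyclic, so it has a filtration whose associated graded module is finitely generated over $B_S[s]$. By generic freeness, there is a nonzero $b(s)\in S[s]$ such that $M_0/M_1$ becomes free over $S[s]$ after inverting $b(s)$. We show that its rank is zero. A power of $b(s)$ then kills the class of $f^s$, as required.

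Choose $S\to\kk$, with $\kk$ of characteristic $p$, such that $b(s)$ has nonzero image. Let $\mathfrak q$ be the kernel of $S[s]\to\kk(s)$. The module $M_j/M_{j+1}$ is obtained from $M_0/M_1$ by the substitution $s\mapsto s+j$, and $b(s+j)\notin\mathfrak q$. So each of these modules is free at $\mathfrak q$, and $\mathcal M/M_0$ is flat at $\mathfrak q$. Therefore
\[
(M_0/M_1)\otimes\kk(s)\hookrightarrow(\mathcal M/M_1)\otimes\kk(s).
\]

The $p$-curvature of the connection $d+s\,d\log f$ is $(s^p-s)(d\log f)^p$. Thus the central operator $\iota(\sigma_j^p)$ acts on $\mathcal M\otimes\kk(s)$ as multiplication by $(s^p-s)^j\sigma_j(d\log f)^p$. It follows that
\[
\sum_j(s^p-s)^{-j}\,\iota(\sigma_j^p)
\]
acts as multiplication by $f^{-p}$. Hence $f^{s+1}$ generates $\mathcal M\otimes\kk(s)$, and $(\mathcal M/M_1)\otimes\kk(s)=0$.
\end{proof}

\subsection{Differential signature}

\begin{proof}[Proof of Theorem~\ref{ThmSignature}]
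If $R$ is not $D$-simple, then $\sdiff(R)=0$ by \cite[Theorem 4.26]{BJN}. In that case the defining sequence converges to zero, and all three assertions hold.

Suppose that $R$ is $D$-simple. Write $R$ as a localization of a normal affine domain $R_0$, and choose a nonzero $c\in R_0$ that vanishes on the singular locus. Some operator on $R$ sends $c$ to $1$. After shrinking $\Spec R_0$, this operator is defined on $R_0$, so Theorem~\ref{ThmMain} applies to $R_0$. Thus $R$ is of klt type. Also, $\gr D_{R|K}$ is a finitely generated $R$-algebra, so $\sdiff(R)$ is a rational limit by \cite[Theorem 9.8]{BJN}.

It remains to prove positivity. Let $K[x_1,\dots,x_d]\subseteq R_0$ be a Noether normalization, and choose $0\ne f\in R_0$ such that every $f\partial_{x_i}$ is a derivation of $R_0$. By induction on $|\alpha|$, the operator $f^{2|\alpha|}\partial^\alpha$ lies in $D^{|\alpha|}_{R|K}$. If $g$ is a nonzero polynomial in the $x_i$ of degree at most $t$, then some $\partial^\alpha g$ with $|\alpha|\leq t$ is a nonzero constant. Hence
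\[
f^{2t}\in D^t_{R|K}\,g.
\]

Let $\theta(s)f^{s+1}=b(s)f^s$ be a Bernstein--Sato equation, with $\theta(s)$ of order at most $\ell$. Choose $j_0\geq0$ larger than every integer root of $b(s)$. For $2t\ge j_0$, repeated use of the equation gives $f^{j_0}\in D^{2\ell t}_{R|K}\,f^{2t}$. By $D$-simplicity, $1\in D^{\ell'}_{R|K}\,f^{j_0}$ for some fixed $\ell'$.

Therefore $g\notin\m^{\langle(2\ell+1)t+\ell'+1\rangle}$ for every nonzero polynomial $g$ of degree at most $t$. The colength of this ideal is then at least $\binom{t+d}d$, and so $\sdiff(R)\ge(2\ell+1)^{-d}>0$.
\end{proof}

\begin{remark}
Normality cannot be omitted. The ring $K[[x^2,x^3,y,xy]]$ has differential signature one \cite[Example 4.32]{BJN}, but it is not Cohen--Macaulay. The converse of Theorem~\ref{ThmSignature}(iii) also fails: the cone over a smooth cubic surface is klt and is not $D$-simple \cite{Mal}.
\end{remark}

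Theorem~\ref{ThmMain} suggests that positive differential signature corresponds to a klt condition on the cotangent bundle, which is stronger than the klt condition on the variety itself. We do not know whether this gives a characterization.

\begin{question}
Let $R$ be a normal affine domain of characteristic zero. If $B$ is finitely generated and $\Spec B$ has symplectic singularities, must $R$ be $D$-simple?
\end{question}

\end{document}
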